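# Isoperimetric stability in mass coordinates: optimal constants and optimal exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the best constant in the sharp quantitative isoperimetric inequality in $\mathbb R^n$ grows exactly linearly in $n$. This is a case of one inequality, optimal up to an absolute factor for every dimension and volume, which also holds on spheres, in Gauss space, and in hyperbolic spaces of dimension at least four. We also find the optimal stability exponents for the Lévy–Gromov and Bakry–Ledoux inequalities, left open by Cavalletti–Maggi–Mondino and Mai–Ohta.

## 1. Results

### 1.1 The optimal constant

Let $E$ have volume $v$ and perimeter $P(E)$ in a space form. Let $I(v)$ be the perimeter of a ball of volume $v$, and let $\alpha(E)=\min|E\triangle B|$, the minimum being over such balls. In $\mathbb R^n$, Fusco, Maggi and Pratelli [FMP] proved
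$$\Big(\frac{\alpha(E)}{v}\Big)^2\le C_n\,\frac{P(E)-I(v)}{I(v)}.$$
To my knowledge, the best previous results on the constant are these.

- Figalli, Maggi and Pratelli [FiMP] obtained $C_n=O(n^{17})$. Lower powers are known for convex sets [Se, KM]. These works also treat anisotropic perimeters.
- On $\mathbb S^n$ and $\mathbb H^n$, the constants in [BDF, BDS] depend inexplicitly on $n$. In $\mathbb H^n$ they also depend on a volume bound.
- In Gauss space, with $v=\Phi(t)$, Barchiesi, Brancolini and Julin [BBJ] proved $\alpha^2\le C(1+t^2)e^{-t^2/2}(P-I(v))$.
- For the $L^p$ Sobolev inequality, the optimal dependence on $n$ is known for $p=2$ [DEFFL] and for every $p>1$ [ZZ]. These results do not cover the isoperimetric endpoint $p=1$.

**Theorem 1.** There is an absolute constant $c>0$ with the following property. Let $M$ be $\mathbb R^n$ or $\mathbb S^n$ with $n\ge2$, or $\mathbb H^n$ with $n\ge4$. Every Borel set $E\subset M$ of volume $v\in(0,|M|)$ satisfies
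$$P(E)-I(v)\ \ge\ c\,|I''(v)|\,\alpha(E)^2. \tag{1}$$
For each such $M$ and each $v$, the inequality fails with $c=4$.

In $\mathbb R^n$ we have $v^2|I''(v)|=(n-1)I(v)/n^2$. Hence **the best $C_n$ is of order $n$**. The proof does not cover $\mathbb H^2$ and $\mathbb H^3$.

**Corollary.** Inequality (1) holds in Gauss space, with half-spaces in place of balls. That is, $\alpha^2\le Ce^{-t^2/2}(P-I(v))$.

### 1.2 The optimal exponents

Now let $(X,d,\mathfrak m)$ be an essentially non-branching $\mathsf{CD}(K,N)$ probability space of full support, with $K>0$. When $N=\infty$, assume it is a complete weighted Riemannian manifold. Let $I$ be the isoperimetric profile of the one-dimensional model. For $\mathfrak m(E)=v\in(0,1)$, the Lévy–Gromov and Bakry–Ledoux inequalities [CM, BL] state that
$$\delta:=P(E)-I(v)\ge0.$$

For $K=N-1$, define $r_v$ by $\int_0^{r_v}\sin^{N-1}=v\int_0^\pi\sin^{N-1}$. Cavalletti, Maggi and Mondino [CMM] proved the next estimate with exponent $N/(N^2+2N-1)$, and with $N/(N^2+N-1)$ on manifolds. They left the sharp exponent open.

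**Theorem 2.** Let $1<N<\infty$ and $K=N-1$. For some $x\in X$,
$$\mathfrak m\big(E\triangle B(x,r_v)\big)\le C(N,v)\,\delta^{1/N}.$$
The exponent is optimal in this class of spaces for every $N$. For integer $N$, it remains optimal if the radius may be chosen freely.

For $K=1$, the model density is $h_*(t)=c_N\cos^{N-1}(t/\sqrt{N-1})$ on $|t|<\frac\pi2\sqrt{N-1}$, or the standard Gaussian if $N=\infty$. Let $t_s$ be its $s$-quantile. A *guiding function* for $E$ is a 1-Lipschitz function $u$ maximizing $\int u\,(v-1_E)\,d\mathfrak m$.

**Theorem 3.** Let $2\le N\le\infty$ and $K=1$. Let $u$ be a guiding function, normalized by $\mathfrak m(u<t_v)=v$. Then
$$\mathfrak m\big(E\triangle\{u<t_v\}\big)\le C(v)\sqrt\delta,\qquad \|u_\#\mathfrak m-h_*\,dt\|_{TV}\le C(v)\,\delta .$$
The constants do not depend on $N$. Both exponents are optimal for $N=\infty$.

For $N=\infty$, Mai and Ohta [MO1, MO2] obtained such estimates with any exponent below $1/9$, the first one only for $v\ne1/2$. Estimates that survive as $N\to\infty$ were asked for in [CMM].

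### 1.3 Method

The starting point is the lower bound of Lussardi, Peletier and Röger for a membrane energy [LPR], which extends [PR]. They parametrize a set along transport rays and replace arclength by mass. The excess energy then controls the fluctuation of the mass per ray and the tilt between the rays and the normal.

In §2 we use mass coordinates on the rays that transport $E$ to its complement. In §3 we use them on the rays of a nearby ball, and keep the tilt term. In both cases mass fluctuations are weighted by the concavity of $I$.

The proof of Theorem 1 also borrows the excess identity of [FJ], and the splitting by size and local-to-global scheme of [DEFFL]. Calibrating fields are used for related purposes in [HL, ZZ].

## 2. Proofs of Theorems 2 and 3

Rescale so that $K=1$. In this section constants depend only on $v$ if $N\ge2$, and on $(v,N)$ otherwise. The model profile satisfies
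$$II''=-1-\frac{(I')^2}{N-1}.$$
For $N\ge2$ it lies between the Gaussian profile and $1/2$. Thus $I''\le-c$, and $I,1/I,I',I''$ are bounded on compact subsets of $(0,1)$, uniformly in $N\ge 2$. Also $g(s)=I(s)/s$ satisfies $g'\le-c$.

### 2.1 Rays

We use the localization theorem [K, CM], in the form used in [CMM, MO1]. The transport rays of $u$ give a disintegration $\mathfrak m=\int\mathfrak m_q\,dq$ into probability measures with $\mathfrak m_q(E)=v$. The function $t=u$ is an arclength coordinate on almost every ray. In this coordinate $\mathfrak m_q$ has a density $h_q$ satisfying, as distributions,
$$(\log h_q)''+\frac{((\log h_q)')^2}{N-1}\le-1. \tag{2}$$
The deficits $\delta_q=P_q(E)-I(v)$ on the rays satisfy $\delta_q\ge0$ and $\int\delta_q\,dq\le\delta$.

Introduce the mass coordinate $s=F_q(t)=\mathfrak m_q(u<t)$, and put $J_q(s)=h_q(t)$. The one-dimensional isoperimetric inequality and (2) give
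$$J_q\ge I,\qquad J_q''\le-1/J_q.$$
The set $E$ becomes a set $E_q\subset(0,1)$ of length $v$. Its perimeter is $\sum_iJ_q(s_i)$, summed over its boundary points in $(0,1)$.

An optimal plan from $\mathfrak m|_E/v$ to $\mathfrak m|_{E^c}/(1-v)$ moves almost every point upward along its own ray. Restricting the plan to arbitrary measurable families of rays shows that the mean of $s$ on $E_q$ is at most its mean on the complement. Hence, for almost every $q$,
$$\frac1v\int_{E_q}s\,ds\le\frac12. \tag{3}$$

**Lemma 4.** Let $\tau_q=F_q^{-1}(v)$. For almost every $q$:

(a) $\mathfrak m_q(E\triangle\{u<\tau_q\})\le C\delta_q$;

(b) $J_q(s)\le I(v)+I'(v)(s-v)-c(s-v)^2+C\delta_q$ for all $s\in(0,1)$;

(c) $\|h_q(\tau_q+\cdot)-h_*(t_v+\cdot)\|_{L^1}\le C\delta_q$.

*Proof.* Write $J=J_q$ and $v_0=\min(v,1-v)$. Order the numbers $d_i=\min(s_i,1-s_i)$ decreasingly, and put $R=\sum_{i\ge2}d_i$.

Modulo 2, the function $1_{E_q}$ is a constant plus the sum of the indicators of the end intervals of length $d_i$ cut off by the $s_i$. So $E_q$ differs in measure by at most $R$ from $(0,s_1)$ or from $(s_1,1)$. In particular $|d_1-v_0|\le R$.

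Concavity gives $J(s_i)\ge d_i\sup J$, and $\sum d_i\ge v_0$. Hence
$$\sup J\le C(1+\delta_q). \tag{4}$$
This proves the lemma unless $\delta_q$ is small, which we now assume.

We claim that $R\le C\delta_q$. If $d_1\ge v_0$, then $\delta_q\ge\sum_{i\ge2}I(d_i)\ge cR$. Otherwise
$$\delta_q\ge\sum_i d_i\big(g(d_i)-g(v_0)\big)+g(v_0)(d_1+R-v_0),$$
and all terms are nonnegative. If $d_2\le3v_0/4$, the sum is at least $cR$. If $d_2>3v_0/4$, then $d_1+R-v_0\ge2R/3$. The claim follows.

By (3), $E_q$ cannot be close to $(s_1,1)$. This proves (a), and also $|s_1-v|\le C\delta_q$. Since $J$ is concave and bounded, $J(v)\le I(v)+C\delta_q$.

Choose $s'$ with $I'(s')=J'(v+)$, and put $\lambda=J(v)/I(s')$. Sturm comparison in (2) gives
$$h_q(\tau_q+x)\le\lambda\,h_*(t_{s'}+x). \tag{5}$$
Integrating over $x<0$ and over $x>0$ yields
$$g(s')\le g(v)+C\delta_q,\qquad g(1-s')\le g(1-v)+C\delta_q.$$
Therefore $|s'-v|\le C\delta_q$. It follows that $|\lambda-1|$, $|t_{s'}-t_v|$ and $|J'(v+)-I'(v)|$ are at most $C\delta_q$. Now (5) gives (c), and $J''\le-c$ gives (b). ∎

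### 2.2 Proof of Theorem 3

We may assume $\delta\le1$. The function $V(t)=\mathfrak m(u<t)=\int F_q(t)\,dq$ is absolutely continuous. Apply the isoperimetric inequality of $X$ to the sublevel sets of the 1-Lipschitz function $u$. For almost every $t$,
$$I(V(t))\le P(\{u<t\})\le V'(t)=\int h_q(t)\,dq.$$
By Lemma 4(b), the right side is at most
$$I(v)+I'(v)(V(t)-v)-c\int(F_q(t)-v)^2\,dq+C\delta.$$
Letting $t\to t_v$ bounds the fluctuation of the mass per ray:
$$\int(F_q(t_v)-v)^2\,dq\le C\delta. \tag{6}$$
Together with Lemma 4(a), this proves the first estimate.

By (6), the rays with $|F_q(t_v)-v|>v_0/2$ have measure at most $C\delta$. On the other rays, $J_q\ge I$ shows that $a_q=\tau_q-t_v$ satisfies $|a_q|\le C|F_q(t_v)-v|$.

The variation of $h_*'$ is bounded uniformly for $N\ge2$. So Lemma 4(c) gives $\|h_q-h_*+a_qh_*'\|_1\le C(\delta_q+a_q^2)$ on these rays. Integrating in $q$, we obtain
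$$\|V'-h_*+\bar a\,h_*'\|_1\le C\delta$$
for some number $\bar a$. Integration over $(-\infty,t_v)$ gives $|\bar a|\le C\delta$. This proves the second estimate.

Mai and Ohta normalize by $\int u\,d\mathfrak m=0$. With our normalization, the Poincaré inequality gives $\int u^2\,d\mathfrak m\le C$, so $|\int u\,d\mathfrak m|\le C\sqrt\delta$ by Cauchy–Schwarz. Thus the first estimate also holds with theirs.

*Optimality.* For the second estimate, take a Gaussian conditioned on a long symmetric interval, as in [MO2].

For the first, take the Gaussian plane and $u(x)=|x+Re_1|$ with $R$ large. The ray from $-Re_1$ at angle $\vartheta$ has density proportional to $re^{-(r-b)^2/2}$, where $b=R\cos\vartheta$. Let $\tau(b)$ be its $v$-quantile, and let $E=\{r<\tau(b)\}$. Transport from $E$ to $E^c$ can be carried out upward along these rays, so $u$ is a guiding function.

Up to exponentially small errors, we may restrict to $|\vartheta|<\pi/3$, the variable $z=R\sin\vartheta$ is standard Gaussian, and the distribution function on a ray at $r=b+x$ is $\Phi(x)-\Phi'(x)/b$. Hence
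$$\tau(b)=b+t_v+b^{-1}+O(b^{-2}),\qquad \tau'(b)=O(1),$$
and the density at $\tau(b)$ is $I(v)+O(R^{-2})$. The tilt of $\partial E$ multiplies this density by $1+O(z^2/R^2)$, so $\delta=O(R^{-2})$. For $|z|\le1$, however, $\tau=R+t_v+(1-z^2/2)/R+O(R^{-2})$. So $E$ differs by at least $c/R$ from every sublevel set of $u$. ∎

### 2.3 Proof of Theorem 2

Return to $K=N-1$, and let constants depend on $(N,v)$. The space is compact. Normalize $u$ by $\min u=u(x)=0$.

An initial interval of length $\ell$ in the model has mass at least $c\ell^N$. By Lemma 4(c), the ray $q$ therefore extends at least $r_v-C\delta_q^{1/N}$ below $\tau_q$. Since $u\ge0$, we get $\tau_q\ge r_v-C\delta_q^{1/N}$. Lemma 4(a) and (4) give
$$\mathfrak m_q(\{u<r_v\}\setminus E)\le C\delta_q^{1/N},$$
the case $\delta_q\ge1$ being trivial.

The ball $B=B(x,r_v)$ lies in $\{u<r_v\}$, and $\mathfrak m(B)\ge v$ by Bishop–Gromov. By Jensen's inequality,
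$$\mathfrak m(E\triangle B)\le2\,\mathfrak m(B\setminus E)\le C\delta^{1/N}.$$

*Optimality.* Take $X=[\varepsilon,\pi-\varepsilon]$ with density proportional to $\sin^{N-1}$, and $E=[\varepsilon,r_\varepsilon]$ of mass $v$. Then $r_\varepsilon=r_v+O(\varepsilon^N)$ and $\delta=O(\varepsilon^N)$. A ball of radius $r_v$ either misses $[\varepsilon,r_v/2]$ or contains $(r_\varepsilon,r_v+\varepsilon)$. So it differs from $E$ by at least $c\varepsilon$.

For integer $N$ and a free radius, take the convex spherical simplex
$$X=\{x\in\mathbb S^N:\ x_1,\dots,x_N\ge0,\ \ x_1+\dots+x_N\ge\varepsilon x_{N+1}\}.$$
Let $o=e_{N+1}$, and let $E=X\cap B(o,r_\varepsilon)$ have normalized volume $v$. Again $\delta=O(\varepsilon^N)$. A ball close to $E$ has centre $\exp_o\xi$ and radius $r_\varepsilon+\tau$, with $\xi$ and $\tau$ small. In polar coordinates its boundary is
$$r=r_\varepsilon+\tau+\xi\cdot\theta+o(|\tau|+|\xi|).$$
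The functions $1,\theta_1,\dots,\theta_N$ are linearly independent on the orthant, so the ball differs from $E$ by at least $c|\xi|$. A centre in $X$ has $|\xi|\ge c\varepsilon$. ∎

## 3. Theorem 1 near a ball

**Proposition 5.** There are absolute constants $\alpha_0,c>0$ such that (1) holds whenever $v\le|M|/2$ and $\alpha(E)\le\alpha_0v$.

By approximation we may assume that $E$ is bounded and smooth. We will fix a small absolute $\eta\le1/8$, and then take $\alpha_0$ small in terms of $\eta$. From now on $c$ and $C$ are absolute and do not depend on $\eta$.

### 3.1 Coordinates

Put $k=n-1$, and let $\rho(r)$ be $r$, $\sin r$ or $\sinh r$. Divide volume and perimeter by $|\mathbb S^{k}|$. On the rays from a point $o$, the mass coordinate is $s=\int_0^r\rho^k$. Define
$$S=I(s)=\rho^k,\qquad H=I'(s)=\frac{k\rho'}{\rho},\qquad w=|I''(s)|^{-1/2}=\frac{\rho^{k/2+1}}{\sqrt k},\qquad y=\int_0^s\frac{ds}{w}.$$
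We regard $r,s,S,H,w$ as functions of $y\in(0,Y)$. Here $Y=\infty$ except on the sphere. We have $dH/dy=-1/w$ and $dr/dy=w/S$.

Let $\Sigma$ be the $k$-sphere of radius $\sqrt k$, with uniform probability measure $\sigma$. Identify $M$, minus its poles, with $(0,Y)\times\Sigma$. For a boundary in this cylinder, let $(a,b)\in\mathbb R\times T\Sigma$ be the outer unit normal and $d\omega$ the area element, for the product metric and the measure $dy\,d\sigma$. The metric of $M$ is $w^2(S^{-2}dy^2+S^{-1}g_\Sigma)$, so
$$d\mathrm{vol}=w\,dy\,d\sigma,\qquad dP=\sqrt{S^2a^2+S|b|^2}\;d\omega. \tag{7}$$

The functions $S$ and $w$ increase on $(0,Y/2)$. On the sphere they are symmetric about $Y/2$. Moreover,
$$w(y)/y^5\ \text{ is nonincreasing.} \tag{8}$$
To see this, compute
$$\frac yw\frac{dw}{dy}=\Big(\frac k2+1\Big)\frac{\rho'}{\rho^{k/2}}\int_0^r\rho^{k/2-1},\qquad 
\Big(\frac{\rho^{k/2}}{\rho'}\Big)'=\rho^{k/2-1}\Big(\frac k2-\frac{\rho\rho''}{\rho'^2}\Big).$$
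Where $\rho'>0$, the second identity bounds the first expression by $(k+2)/k$ in $\mathbb R^n$ and $\mathbb S^n$, and by $(k+2)/(k-2)\le5$ in $\mathbb H^n$.

Inequality (1), formulas (7), and the formulas for $dH/dy$ and $dr/dy$ are invariant under separate rescalings of the metric and the measure. We use this to arrange that **$y=w=1$ at $s=v$**. Then $|I''(v)|=1$ and $Y\ge2$.

Write $S_1=S(1)$ and $H_1=H(1)\ge0$. On $(0,1]$ we have $y^5\le w\le1$ and $s\le yw$. Also $S_1-vH_1=\int_0^v s\,w^{-2}ds=\int_0^1(s/w)\,dy$. Therefore
$$\tfrac16\le v\le1,\qquad \tfrac1{72}\le S_1-vH_1\le\tfrac12. \tag{9}$$
By (8) and symmetry, $\log w$ and $\log S$ are $C$-Lipschitz on $[\frac12,\frac32]$. In particular $S\ge c$ there.

Put
$$T(y)=H_1-H(y)=\int_1^y\frac{dy}{w}.$$
For $y\le1$, monotonicity gives $w|T|\le1$. Hence $dS/dy=Hw\le H_1+1\le CS_1$, and so
$$w|T|\le1,\qquad S(y)\le CS_1y\qquad(0<y\le1). \tag{10}$$

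### 3.2 The tilt excess

For a set $F$ and a region $U$, define
$$\mathcal E(F;U)=\int_{\partial F\cap U}(1-\nu\cdot\partial_r)\,dP=\int_{\partial F\cap U}e_S\,d\omega,\qquad e_S=\sqrt{S^2a^2+S|b|^2}-Sa.$$
The point of the coordinate $y$ is that $e_S$ is monotone in $S$. With $a_-=\max(-a,0)$,
$$e_S\ge2Sa_-,\qquad e_S-e_{\tilde S}\ge(S-\tilde S)\,a_-\quad\text{for }\tilde S\le S. \tag{11}$$
This is clear for $a\le0$. For $a>0$, write $e_S=|b|^2/\big(\sqrt{a^2+|b|^2/S}+a\big)$.

Since $\operatorname{div}\partial_r=H$, the total excess of a bounded set is
$$\mathcal E(F)=P(F)-\int_FH\,d\mathrm{vol}. \tag{12}$$
Let $B=\{y<1\}$. As $|E|=|B|$, we obtain
$$P(E)-I(v)=\mathcal E(E)-\int_{E\triangle B}|T|\,d\mathrm{vol}. \tag{13}$$

### 3.3 The centre

Call $\{|y-1|<\eta\}$ the *shell*, and set
$$f(\theta)=\int_{1-\eta}^{1+\eta}(1_E-1_B)\,dy\in[-\eta,\eta],\qquad \beta=|E\triangle B|\ge\alpha(E).$$
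Let $\varphi$ be the Lipschitz radial function that vanishes for $y\ge1+\eta$, is constant for $y\le1-\eta$, and has $d\varphi/dy=-S_1/S$ in the shell. Choose $o$ to maximize $\int_E\varphi$.

In the shell, $\partial_r\varphi\,d\mathrm{vol}=-S_1\,dy\,d\sigma$. So stationarity in $o$ says exactly that $f$ is orthogonal to the spherical harmonics of degree one.

This choice of $o$ minimizes $\int_B\varphi-\int_E\varphi=\int_{E\triangle B}|\varphi-\varphi(1)|$. Comparison with a ball attaining $\alpha(E)$ bounds the minimum by $C\eta\,\alpha(E)$. Splitting $E\triangle B$ at $|y-1|=\eta\sqrt{\alpha_0}$ gives $\beta\le C\sqrt{\alpha_0}$. We may therefore assume that $\beta>0$ is as small as we like in terms of $\eta$.

Almost every ray crosses $\partial E$ transversally. Call a crossing with $a<0$ an *entry*. Put $y_0=1+\eta$ and
$$Q=\mathcal E(E;\{y\le y_0\}),\qquad L=\int_{\partial E\cap\{y\le y_0\}}Sa_-\,d\omega,\qquad A=\|f\|_2^2+2L,$$
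$$p=\sigma(|f|=\eta),\qquad G=E\cap\{y>y_0\},\qquad \mu=|G|.$$
By the area formula, $L$ is the average over rays of the sum of $S$ over the entries with $y\le y_0$. In particular, the rays with an entry in $(1-\eta,y_0]$ have measure at most $CL$.

### 3.4 The excess controls $A$

Let $\bar f=\int f\,d\sigma$. We claim that
$$Q\ge(1-C\eta)A-\bar f^{\,2}. \tag{14}$$

Take $W=-3\nabla(1-\Delta)^{-1}f$ on $\Sigma$. Nonnegative Ricci curvature gives $\|\nabla e^{t\Delta}f\|_\infty\le\|f\|_\infty/\sqrt{2t}$ [BGL, §4.7]. Integrating against $e^{-t}dt$ gives $|W|\le4\eta$.

In the shell, Cauchy–Schwarz yields
$$\sqrt{S^2a^2+S|b|^2}\ \ge\ b\cdot W+|a|\sqrt{S^2-S|W|^2}\ \ge\ b\cdot W+(S-j)|a|,$$
where $j=\frac12(1+C\eta^2)|W|^2$ depends only on $\theta$. Thus
$$e_S\ge b\cdot W-ja+2(S-j)a_-.$$
Integrate over $\partial E$ in the shell. The first term gives $\int f\operatorname{div}W\,d\sigma$ by the divergence theorem, which applies because $W$ is continuous and in $W^{1,2}$. Exits and entries alternate on each ray, so $\int ja\,d\omega\le\int j\,d\sigma$. Using (11) on the rest of $\{y\le y_0\}$, we get
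$$Q\ge\sum_\lambda\Big[\frac{3\lambda}{1+\lambda}-(1+C\eta^2)\frac{9\lambda}{2(1+\lambda)^2}\Big]\|f_\lambda\|_2^2+(2-C\eta^2)L.$$
Here $f_\lambda$ is the component of $f$ in the $\lambda$-eigenspace of $-\Delta$. The eigenvalues are $\ell(\ell+k-1)/k$, so they lie in $\{0,1\}\cup[2,\infty)$. We have $f_1=0$, and the bracket is at least $1-C\eta^2$ for $\lambda\ge2$. This proves (14).

### 3.5 The negative term in $\{y\le y_0\}$

We claim that
$$\int_{(E\triangle B)\cap\{y\le y_0\}}|T|\,d\mathrm{vol}\le\big(\tfrac12+C\eta\big)A+p. \tag{15}$$

On a ray with no entry in the shell, $E\triangle B$ meets the shell in the interval between $1$ and $1+f$. This contributes at most $(\frac12+C\eta)f^2$. The other rays contribute at most $C\eta^2L$ in the shell.

Next consider $\{y\le1-\eta\}\setminus E$, and call its volume $\mu_{\rm in}$. On a given ray, let $y_e$ be the highest entry with $y_e\le y_0$, if there is one. Since $|T|\le H$ in $B$, the points below $y_e$ contribute at most
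$$S(\min(y_e,1))\le(1+C\eta)S(y_e).$$
Their volume is at most $CS(y_e)$, because $I(s)/s\ge S_1/v\ge c$ for $s\le v$.

If some point of this set has no entry between it and $y_0$, then $f=-\eta$ on its ray. Such a ray contributes at most $S_1-vH_1\le\frac12$ to the integral and at most $1$ to the volume.

This proves (15), and also
$$\mu_{\rm in}\le CL+p,\qquad \beta\le C\big(\|f\|_2+L+p+\mu\big). \tag{16}$$

### 3.6 Few rays have $|f|=\eta$

We claim that, for $\beta$ small,
$$p\le\eta\,(Q+A). \tag{17}$$

Consider the layer $U=\{1+\eta/2<y<1+\eta\}$. A ray with no entry in the shell crosses $\partial E$ at most once in $U$, and only if $f>\eta/2$. On any other ray, the number of crossings in the shell is at most three times the number of entries. Hence $\int_{\partial E\cap U}|a|\,d\omega\le C\eta^{-2}A$.

Since $S\ge c$, (11) gives $|b|\le C(e_S+|a|)$. By the coarea formula, the slices $E_y\subset\Sigma$ satisfy
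$$\int_{1+\eta/2}^{1+\eta}P_\Sigma(E_y)\,dy=\int_{\partial E\cap U}|b|\,d\omega\le C\eta^{-2}(Q+A).$$

A subset of $\Sigma$ of measure $x\le\frac12$ has perimeter at least $cx\sqrt{\log(1/x)}$. For $k\ge2$ this follows from [BL], since $\mathrm{Ric}_\Sigma\ge\frac12$. For the circle it is immediate.

All these slices have $\sigma(E_y)\ge\sigma(f=\eta)$, and at least half of them have $\sigma(E_y)\le C\beta/\eta$. Therefore
$$\sigma(f=\eta)\sqrt{\log\frac{\eta}{C\beta}}\le C\eta^{-3}(Q+A).$$
The same argument for $E^c$ in $\{1-\eta<y<1-\eta/2\}$ bounds $\sigma(f=-\eta)$. This proves (17).

### 3.7 The outer part

We claim that, for $\beta$ small,
$$\mathcal E(E;\{y>y_0\})\ge\int_GT\,d\mathrm{vol}+\mu-C\eta\,(p+L). \tag{18}$$
The coefficient of $T$ must be exactly one. To achieve this, we slide $G$ down the rays to the origin and apply the sharp isoperimetric inequality there.

**Small sets.** Put $\Lambda=I(\beta)/\beta$ and $\Theta=\Lambda-H_1$. If $|F|\le\beta$, then $P(F)\ge\Lambda|F|$, so (12) gives
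$$\mathcal E(F)\ge\int_F(\Theta+T)\,d\mathrm{vol}. \tag{19}$$
The product $I|I''|$ is proportional to $\rho^{-2}$. So for $\beta\le s\le v$ we have $|I''(s)|\ge S_1/I(s)\ge S_1/(\Lambda s)$. Hence
$$\Theta\ge I'(\beta)-H_1\ge\frac{S_1}{\Lambda}\log\frac v\beta.$$
By (9), $\Lambda\le(72\Theta+6)S_1$. Thus $\Theta(72\Theta+6)\ge\log\frac1{6\beta}$, and $\Theta\to\infty$ as $\beta\to0$, uniformly in $M$ and $v$.

**A cut on the sphere.** Let $\mu'=|E\cap\{y>y_0+\eta\}|$. In the noncompact cases, put $y_*=\infty$, $G_1=G$ and $G_2=\emptyset$.

On the sphere put $y_*=\max(\frac32,\frac Y2)$. We check that the annulus $\{\frac54<y<y_*\}$ has width at least $c$. Both $r(\frac54)-r(1)$ and $r(\frac32)-r(\frac54)$ are comparable to $1/S_1$. The inequality $\frac\pi2-r\ge\sin r\cos r$ becomes $r(Y/2)-r(1)\ge H_1/S_1$ after our rescaling. So the width is at least $c(1+H_1)/S_1$, which is at least $c$ by (9).

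By the coarea formula, we can cut $G$ along a level of $y$ in this annulus, with a cut of area at most $C\mu'$. Call the lower part $G_1$ and the upper part $G_2$. In all cases,
$$\mathcal E(E;\{y>y_0\})\ge\mathcal E(G_1;\{y>y_0\})+\mathcal E(G_2)-C\mu'. \tag{20}$$

**Sliding.** Let $\tilde G=\{(y-y_0,\theta):(y,\theta)\in G_1\}$. The bottom of $G_1$ collapses to $o$. For $y_0<y<y_*$ we have
$$S(y-y_0)\le S(y),\qquad w(y-y_0)\le w(y).$$
Indeed, either $y\le Y/2$, or $y\le\frac32$ and $y-y_0\le\frac12\le Y-y$. So $|\tilde G|\le\beta$.

On the *thin layer* $\{y_0<y\le y_0+\eta\}$, (10) even gives $S(y-y_0)\le S(y)/2$. Let $L'$ be the integral of $Sa_-$ over $\partial E$ in this layer. Sliding preserves $a$, $b$ and $d\omega$, so (11) gives
$$\mathcal E(G_1;\{y>y_0\})\ge\mathcal E(\tilde G)+\tfrac12L'. \tag{21}$$

**Comparing weights.** Apply (19) to $\tilde G$ and to $G_2$. For $y_0+\eta<y<y_*$, put $\kappa=w(y-y_0)/w(y)\le1$. By (8), $\kappa\ge(1-y_0/y)^5$, so
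$$\kappa\ge(\eta/2)^5,\qquad 1-\kappa\le10/y.$$
We have $w\ge c$ on $[1,y_*)$ and $w\ge\eta^5$ on $[\eta,1]$. Hence $T(y)\le Cy$ and $T(y)-T(y-y_0)\le C\eta^{-5}$. It follows that
$$\kappa\big(\Theta+T(y-y_0)\big)\ge T(y)+\Theta',\qquad \Theta':=(\eta/2)^5\Theta-C\eta^{-5}.$$

In the thin layer, (10) gives $w(y-y_0)\big(\Theta+T(y-y_0)\big)\ge-1$, while $w(y)(T(y)+1)\le C$. A ray meeting $E$ in this layer has $f=\eta$ or has an entry in $(1-\eta,y_0+\eta]$. So the $dy\,d\sigma$-measure of $E$ in the layer is at most $C\eta(p+L+L')$.

Combining these bounds with (20) and (21),
$$\mathcal E(E;\{y>y_0\})\ge\int_G(T+1)\,d\mathrm{vol}+(\Theta'-C)\mu'+\tfrac12L'-C\eta(p+L+L').$$
Taking $\eta$ small and then $\beta$ small proves (18).

### 3.8 Proof of Proposition 5

The constraint $|E|=|B|$ gives $|\bar f|\le C\eta\beta+\mu+\mu_{\rm in}$. Also $\mu+\mu_{\rm in}\le\beta\le\eta$. By (16),
$$\beta^2\le C(A+p+\mu),\qquad \bar f^{\,2}\le C\eta\,(A+p+\mu).$$
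Insert the second bound and (17) into (14). This gives
$$A\le(1+C\eta)Q+C\eta\mu,\qquad p\le C\eta(Q+\mu).$$
Finally, (13), (15) and (18) yield, for $\eta$ small,
$$P(E)-I(v)\ \ge\ Q+\mu-\big(\tfrac12+C\eta\big)A-Cp\ \ge\ \tfrac14(Q+\mu)\ \ge\ c\beta^2\ \ge\ c\,\alpha(E)^2.\qquad∎$$

## 4. Completion of the proofs

By complementation and approximation, assume that $v\le|M|/2$ and that $E$ is bounded and has finite perimeter. Suppose $\alpha(E)>\alpha_0v$. It suffices to find $F$ with
$$|F|=v,\qquad P(F)\le P(E),\qquad \alpha(F)=\alpha_0v. \tag{22}$$
Indeed, $\alpha(E)\le2v$, so Proposition 5 for $F$ then gives (1) for $E$ with constant $c\alpha_0^2/4$.

### 4.1 Euclidean and hyperbolic space

The polarization $F^U$ of a set toward a half-space $U$ preserves volume and does not increase perimeter [Ba]. It depends continuously on $U$ in $L^1$.

Let $E\subset B(o,R)$. By compactness, some $F$ minimizes $\int_Fd(o,x)\,dx$ among subsets of $B(o,R)$ with $|F|=v$, $P(F)\le P(E)$ and $\alpha(F)\ge\alpha_0v$.

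Since $F$ is not a ball, there are density points $x$ of $F$ and $x'$ of $F^c$ with $d(o,x')<d(o,x)$. Let $U$ consist of the points closer to $x'$ than to $x$. Then $F^U\subset B(o,R)$, and its integral is strictly smaller. Therefore $\alpha(F^U)<\alpha_0v$.

Move $U$ continuously until it contains $B(o,R)$, at which point $F^U=F$. Some intermediate polarization satisfies (22).

### 4.2 The sphere

Let $F$ minimize perimeter subject to $|F|=v$ and $\alpha(F)\ge\alpha_0v$. Suppose $\alpha(F)>\alpha_0v$. Then $F$ is an $L^1$-local minimizer at fixed volume. We show that it is a ball, following [BCE].

We use the standard regularity theory for such minimizers [Ma, Mo, MR]. The reduced boundary $\Gamma$ is smooth, has constant mean curvature $kh$, and has a singular set of dimension at most $n-8$. There are cutoffs $\chi_j\in C_c^\infty(\Gamma;[0,1])$ with $\chi_j\to1$ and $\int|\nabla\chi_j|^2\to0$. For compactly supported $\phi$ of mean zero,
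$$\mathcal Q(\phi)=\int_\Gamma|\nabla\phi|^2-(|\mathrm{II}|^2+k)\phi^2\ \ge0.$$
For a uniformly bounded sequence of test functions whose means tend to zero, subtracting multiples of a fixed bump function gives $\liminf\mathcal Q\ge0$. Testing with $\chi_j$ times a bounded, locally constant function of mean zero shows that $\Gamma$ is connected.

Let $x\in\mathbb R^{n+1}$ be the position vector and $V=x+h\nu$. Then $\Delta x=-kV$ and $\Delta\nu=-|\mathrm{II}|^2\nu-khx$. Hence
$$(\Delta+|\mathrm{II}|^2+k)V=(|\mathrm{II}|^2-kh^2)\,x.$$
Also $k\int\chi_jV=\int\nabla\chi_j\cdot\nabla x\to0$. Testing with the components of $\chi_jV$ gives
$$0\le\lim_j\sum_i\mathcal Q(\chi_jV_i)=-\int_\Gamma\big(|\mathrm{II}|^2-kh^2\big).$$
So $\Gamma$ is umbilic. Being connected, it lies in a round hypersphere. Thus $F$ is a ball, a contradiction. This proves (22), and hence (1).

### 4.3 Optimality

Let $g=\theta_1\theta_2$ on $\Sigma$. Its eigenvalue is $\lambda=2(k+1)/k\le4$. By (7), the set $E_\varepsilon=\{s<v+\varepsilon g\}$ has volume $v$ and
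$$P(E_\varepsilon)-I(v)=\tfrac12(\lambda-1)|I''(v)|\,\|g\|_2^2\,\varepsilon^2+o(\varepsilon^2).$$
Nearby balls of volume $v$ correspond, to first order, to linear functions of $\theta$. These are odd and $g$ is even, so $\alpha(E_\varepsilon)=\varepsilon\|g\|_1+o(\varepsilon)$.

Integrating $x_1x_2$ against a Gaussian in polar coordinates gives $\|g\|_2^2\le\frac{\pi^2}4\|g\|_1^2$. So the constant in (1) cannot exceed $3\pi^2/8<4$. This completes the proof of Theorem 1. ∎

### 4.4 Proof of the Corollary

By approximation, let $E\subset\mathbb R^d$ be bounded and smooth. Apply (1) to $\{x:(x_1,\dots,x_d)\in E\}$ on the $n$-sphere of radius $\sqrt n$, with its probability measure. As $n\to\infty$, the volume, the perimeter, $I$ and $I''$ converge to their Gaussian counterparts.

After a rotation fixing the first $d$ coordinates, the optimal caps depend on only $d+1$ coordinates. A subsequence converges to a half-space $U\subset\mathbb R^{d+1}$. The number $\varepsilon=\gamma_{d+1}((E\times\mathbb R)\triangle U)$ then satisfies
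$$c\,|I''(v)|\,\varepsilon^2\le P(E)-I(v).$$

Some slice $U_z\subset\mathbb R^d$ has $\gamma_d(E\triangle U_z)\le\varepsilon$. This slice is a half-space, the empty set, or the whole space. Replacing it by a nested half-space of measure $v$ gives $\alpha(E)\le2\varepsilon$. Finally, $|I''(v)|=1/I(v)=\sqrt{2\pi}\,e^{t^2/2}$. ∎
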